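\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\theoremstyle{definition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Hy}{\mathbf H}
\newcommand{\En}{\mathsf E}
\newcommand{\hd}{\mathsf h}
\newcommand{\fb}{\mathsf f}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\Lie}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
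\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SO}{SO}

\title[Hyperk\"ahler moduli without boundary]{Hyperk\"ahler moduli without boundary\\ and finiteness of deformation classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that in each dimension there are finitely many deformation classes of irreducible holomorphic symplectic (IHS) manifolds with $b_2\geq 4$. These are the classes whose hyperk\"ahler metrics are not rigid. Finiteness was known for $b_2\geq5$, by an argument which starts from a type~III degeneration. The case $b_2=3$ remains open.

The new case is that of an anisotropic Beauville--Bogomolov--Fujiki form, where there are no degenerations of type~II or~III and no Lagrangian fibrations. We show that every such class with $b_2=4$ contains a metric whose curvature, diameter and inverse volume are bounded in terms of the dimension.

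The proof attaches to a hyperk\"ahler metric the quaternionic Monge--Amp\`ere energy of its curvature. This energy satisfies a differential inequality on the moduli space of metrics. We bound the error term on average by a height inequality for families of Calabi--Yau varieties, applied over Shimura curves.
\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

The known irreducible holomorphic symplectic (IHS) manifolds are the deformations of Hilbert schemes of points on K3 surfaces, of generalised Kummer varieties \cite{Bea83}, and of O'Grady's two examples. The \textit{finiteness problem} asks whether the number of deformation classes in each dimension is finite.

Recent progress has come from the boundary of the moduli space. Kennedy-Hunt describes the type~II and type~III boundary of the generalised Kummer locus by logarithmic and tropical methods \cite{KH26}. For an arbitrary deformation class, Engel and Mauri use a type~III degeneration to construct a Lagrangian fibration \cite{EM26}; see also \cite{OAI26}. Lagrangian fibred IHS manifolds of fixed dimension lie in finitely many deformation classes \cite{EFGMS}.

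A boundary can exist only if the Beauville--Bogomolov--Fujiki form $q$ on $H^2(X,\Q)$ represents zero. This form has signature $(3,b_2-3)$, so it does represent zero when $b_2\geq 5$. When $b_2=4$ it may be anisotropic. The polarised period spaces are then compact Shimura curves, and no deformation of $X$ has a Lagrangian fibration. This paper treats that case, and so settles the finiteness problem for every class whose hyperk\"ahler metrics have moduli other than scale.

\begin{maintheorem}\label{A}
For each $n$ there are finitely many deformation classes of IHS manifolds of dimension $2n$ with $b_2\geq 4$.
\end{maintheorem}

The isotropic case is quoted from \cite{EM26,EFGMS}. Our contribution is the anisotropic case, which follows from the next theorem and does not use those papers. Both theorems are proved in Section~\ref{sec:end}.

\begin{maintheorem}\label{B}
There is a constant $C=C(n)$ such that every deformation class of IHS manifolds of dimension $2n$, with $b_2=4$ and $q$ anisotropic, contains a hyperk\"ahler metric satisfying
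$$|R|\leq C,\qquad \diam\leq C,\qquad \vol\geq C^{-1}.$$
\end{maintheorem}

We find this metric by averaging over the moduli space. The argument has four ingredients, none of which assumes that $b_2=4$.

\subsection{The role of the curvature potential}
The curvature $R$ of a hyperk\"ahler metric $g$ defines a non-negative symmetric form $\Theta(\xi,\xi)=|R(\xi,\cdot)|^2$. Call $g$ \textit{normalised} if the mean of $|R|^2$ is $4n$. Then $\Theta=g+H\phi$, where $H$ is the quaternionic Hessian and $\phi$ is a function of mean zero. We let $\En(g)\geq 0$ be the quaternionic Monge--Amp\`ere energy of $\phi$ (Definition~\ref{def:energy}). This one number detects both collapse and bubbling.

\begin{maintheorem}[Section~\ref{sec:geom}]\label{C}
The diameter and curvature of a normalised hyperk\"ahler metric on an IHS manifold are bounded in terms of $n$ and an upper bound for $\En$.
\end{maintheorem}

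\subsection{A differential inequality on hyperbolic space}
The \textit{period plane} of $g$ is the span of its three K\"ahler classes. Let $V\subset H^2(X,\R)$ have signature $(3,1)$. The positive three-planes in $V$ form a hyperbolic three-space $\Hy$, and $\En$ is locally a function on $\Hy$. Choosing one of the complex structures $I$ of $g$ singles out a holomorphic disc in $\Hy$, along which the K\"ahler class of $I$ is constant. The \textit{height density} $\hd(g,I)$ is, up to a constant, the fibre integral of $c_2\wedge\rho^{2n-1}$ over this disc, where $\rho$ is the fibrewise Ricci-flat form (Definition~\ref{def:h}).

\begin{maintheorem}[Section~\ref{sec:ineq}]\label{D}
For every choice of $I$ we have $\Delta_{\Hy}\En+\En\leq \hd(g,I)$.
\end{maintheorem}

The sign of the term $+\En$ is what matters. On a compact quotient of $\Hy$ it bounds the mean of $\En$ by the mean of $\hd$. The mean of $\hd$ along a Shimura curve is in turn bounded by an intersection number.

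\subsection{Heights and Seshadri constants}
We need a bound on this intersection number which is independent of the degree of the polarisation. We therefore scale the polarisation to have bounded volume, and use Seshadri constants $\eps(L,y)$ in place of integrality.

\begin{maintheorem}[Section~\ref{sec:height}]\label{E}
Let $\pi\colon\cX\to S$ be a flat projective morphism to a smooth projective curve. Suppose the fibres are varieties of dimension $d\geq2$ with canonical singularities and trivial canonical bundle, and that $\delta=\deg\pi_*K_{\cX/S}>0$. Let $L$ be a relatively ample $\Q$-line bundle with $L^{d+1}=0$. If some smooth fibre has $L^d\leq v$ and $\eps(L,y)\geq\eps>0$ at every point $y$, then
$$c_2(\cX/S)\cdot L^{d-1}\leq C(d,v,\eps)\,\delta.$$
\end{maintheorem}

The hypothesis on Seshadri constants is supplied by the twistor family.

\begin{maintheorem}[Section~\ref{sec:sesh}]\label{F}
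Let $g$ be a normalised hyperk\"ahler metric on an IHS manifold $X$, with rational period plane. There is a dense open set of complex structures $I$ in its twistor sphere for which $\eps(\omega_I,y)\geq c(n)>0$ at every $y\in X$.
\end{maintheorem}

\subsection{Outlook: the rigid case}
This paper does not solve the whole finiteness problem. When $b_2=3$ the moduli space of normalised metrics is a point, and there is nothing to average over. By Theorem~\ref{C} and the argument of Section~\ref{sec:end}, the remaining problem is equivalent to bounding $\En$ for these rigid metrics.

\subsection{Outline}
The proof of Theorem~\ref{B} is the following chain of estimates.
\begin{center}
\begin{tabular}{l|l|c}
\textbf{Quantity bounded} & \textbf{In terms of} & \textbf{Section}\\ \hline
Curvature and diameter & The energy $\En$ & \ref{sec:geom}\\
$\Delta_{\Hy}\En+\En$ & The height density $\hd$ & \ref{sec:ineq}\\
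Seshadri constants, from below & The dimension & \ref{sec:sesh}\\
$c_2\cdot L^{2n-1}$ & Seshadri constants and $\delta$ & \ref{sec:height}\\
The means of $\hd$ and $\En$ & $c_2\cdot L^{2n-1}/\delta$ & \ref{sec:avg}
\end{tabular}
\end{center}

\subsection{Related literature}
Huybrechts proved finiteness of deformation classes on a fixed smooth manifold \cite{Huy03}, and we use his theorem at the last step. The closest result to Theorem~\ref{A} is \cite[Corollary~1.3]{EM26}, which assumes $b_2\geq5$. Engel and Marquand report a classification of all IHS manifolds with $b_2\geq5$ \cite{EMa26}. It also begins with a Lagrangian fibration, and we do not use it.

Several ideas are adapted from elsewhere. The form $\Theta$ represents the Rozansky--Witten class of the theta graph \cite{Kap99,HS01}. Lemma~\ref{lem:mono} is a quaternionic version of Hamilton's matrix Harnack estimate \cite{Ham93}. Theorem~\ref{D} is modelled on the curvature formula for the Deligne pairing, and $\En$ plays the role of a Margulis function \cite{EMM98}. The first step towards Theorem~\ref{E} is Viehweg's use of log canonical thresholds to bound direct images \cite{Vie95}; Harder--Narasimhan filtrations are used in a similar way in \cite{CP21}. Anella and H\"oring applied the Demailly--P\u{a}un theorem to very general IHS manifolds \cite{AH}, and Lemma~\ref{lem:diff} is an analogue of the differentiation lemma of \cite{EKL95}.

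\subsection*{Notation}
Throughout, $X$ is a compact IHS manifold of complex dimension $2n$. For a hyperk\"ahler structure $(g,I,J,K)$ we put $\omega_A=g(A\cdot,\cdot)$ and $\sigma=\omega_J+i\omega_K$. The Riemannian probability measure is $\mu$, and $L^p$ norms are taken with respect to it. We write $\Delta=\tr\Hess$ and $d^cu=-du\circ I$. Sums over $\mathbf q$ run over $\{1,I,J,K\}$. Unless stated otherwise, $c$ and $C$ are positive constants depending only on $n$, which may change from line to line.

\section{Preliminaries: quaternionic potential theory}

\subsection{The quaternionic Hessian}
We follow \cite{AV10}. A symmetric bilinear form $A$ on a hypercomplex manifold is \textit{hyperhermitian} if it is invariant under $I,J,K$. It corresponds to the $(2,0)$-form $\Omega_A=A(J\cdot,\cdot)+iA(K\cdot,\cdot)$, and we call $A$ \textit{closed} if $\partial\Omega_A=0$. Conjugating $\partial$ by the map $\gamma\mapsto\overline{J\gamma}$ on $(*,0)$-forms gives a second differential $\partial_J$. It anticommutes with $\partial$, and kills $\Omega_A$ when $A$ is closed. The \textit{quaternionic Hessian} of a function is the closed hyperhermitian form
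\begin{equation}\label{eq:H}
Hu(\xi,\xi)=dd^cu(\xi,I\xi)+dd^cu(J\xi,K\xi).
\end{equation}
We rescale $\partial_J$ so that $\Omega_{Hu}=\partial\partial_Ju$.

On a hyperk\"ahler manifold $Hu(\xi,\xi)=\sum_{\mathbf q}\Hess u(\mathbf q\xi,\mathbf q\xi)$, so $\tr Hu=4\Delta u$. Define mixed determinants by $\Omega_{A_1}\wedge\dots\wedge\Omega_{A_n}=\det(A_1,\dots,A_n)\,\sigma^n$. They are non-negative on non-negative forms, and $\det(A,g,\dots,g)=\tr A/4n$. If $g+Hu\geq0$ then $\MA(u)=\det(g+Hu,\dots,g+Hu)\mu$ is a probability measure on $X$. Stokes' theorem gives, for closed $A_2,\dots,A_n\geq0$ and a smooth non-increasing function $\chi$,
\begin{equation}\label{eq:ibp}
\int\chi(u)\det(Hu,A_2,\dots,A_n)\,d\mu=-\int\chi'(u)\det\Big(\sum_{\mathbf q}(du\circ\mathbf q)^2,A_2,\dots,A_n\Big)d\mu\geq0.
\end{equation}

\subsection{The curvature potential}
We state the next lemma in a form which also applies to families.

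\begin{lemma}\label{lem:closed}
Let $Q$ be a hypercomplex manifold and $\cV\subset TQ$ a quaternionic subbundle with a hyperhermitian metric. Suppose the associated bivector $\sigma^{-1}\in\Lambda^2\cV^{1,0}$ is holomorphic on $(Q,I)$. Let $\cR$ be the curvature of a metric connection, of type $(1,1)$ for $I$, $J$ and $K$. Then
$$\Theta(\xi,\eta)=\sum_e\langle\cR(\xi,e),\cR(\eta,e)\rangle,$$
where $e$ runs over an orthonormal basis of $\cV$, is a closed non-negative hyperhermitian form on $Q$.
\end{lemma}
\begin{proof}
Only closedness needs proof. The form $\langle\cR\wedge\cR\rangle$ is closed of type $(2,2)$, so its contraction with $\sigma^{-1}$ is a $\bar\partial$-closed $(0,2)$-form. In a unitary frame $e_a$ of $\cV^{1,0}$, the bivector $\sigma^{-1}$ is a constant multiple of $\sum e_a\wedge J\bar e_a$. We have $\cR(e_a,J\bar e_a)=0$ and $\cR(J\bar e_a,\bar\eta)=-\cR(\bar e_a,J\bar\eta)$. Hence the contraction is a non-zero constant multiple of $(\bar\xi,\bar\eta)\mapsto\Theta(J\bar\xi,\bar\eta)$, that is, of $\overline{\Omega_\Theta}$.
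\end{proof}

Take $Q=X$, $\cV=TX$ and $\cR=R$. Since $H^{2,0}(X)=\C\sigma$, the $\partial\partial_J$-lemma gives a unique constant $\beta$ and function $\phi$ with
\begin{equation}\label{eq:theta}
\Theta=\beta g+H\phi,\qquad\int\phi\,d\mu=0.
\end{equation}
Taking traces, $|R|^2=4n\beta+4\Delta\phi$. So $g$ is normalised exactly when $\beta=1$.

Hitchin and Sawon prove that $\beta^n\vol(X)$ is a positive dimensional constant times $\int_X\operatorname{td}^{1/2}$ \cite{HS01}. This characteristic number is therefore positive. It is rational with bounded denominator, and it is at most one \cite{Jia23}. Hence
\begin{equation}\label{eq:vol}
c\leq\beta^n\vol(X)\leq C.
\end{equation}
Normalised metrics in one deformation class have the same volume, and so the same value of $q(\omega_I)$.

\begin{definition}\label{def:energy}
Let $g$ be normalised. Put $\En_j=-\int\phi\det(\Theta,\dots,\Theta,g,\dots,g)\,d\mu$, with $j$ copies of $\Theta$. The \textit{energy} of $g$ is $\En=\frac1{n+1}\sum_{j=0}^n\En_j$.
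\end{definition}

By \eqref{eq:ibp} we have $0=\En_0\leq\En_1\leq\dots\leq\En_n$, and $n\En_1=\|\nabla\phi\|_2^2$. Therefore
\begin{equation}\label{eq:en}
\|\nabla\phi\|_2^2\leq(n+1)\En,\qquad-\int\phi\,\MA(\phi)\leq(n+1)\En.
\end{equation}

\section{The energy controls the geometry}\label{sec:geom}

Let $g$ be normalised, with diameter $D$ and heat semigroup $P_t$. We use three consequences of the Li--Yau estimates \cite{LY86}, none of which needs a non-collapsing hypothesis. For $f\geq0$:
\begin{enumerate}[label=(L\arabic*),leftmargin=*]
\item $P_tf(y)$ is at least $c$ times the mean of $f$ on $B(y,\sqrt t)$.
\item $P_tf(y)\leq CP_{2t}f(z)$ if $d(y,z)\leq3\sqrt t$.
\item $|P_tf-\int f\,d\mu|\leq Ce^{-ct/D^2}\|f\|_1$ for $t\geq D^2$. The same holds for $t\geq1$ if $C$ may depend on an upper bound for $D$.
\end{enumerate}

\subsection{A monotonicity formula}

\begin{lemma}\label{lem:mono}
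Let $\Psi=g+H\psi\geq0$ and $f=\tr\Psi$. Then $t^2P_tf(x)$ is non-decreasing in $t$ for every $x$.
\end{lemma}
\begin{proof}
We use three identities.
\begin{enumerate}[leftmargin=*]
\item $\sum_{\mathbf q}R(\eta,\mathbf q\xi,\mathbf q\xi,\eta)=0$. By the Bianchi identity this sum is $R(\eta,I\eta,I\xi,\xi)+R(\eta,I\eta,IJ\xi,J\xi)$. The two terms cancel because $R(\eta,I\eta)$ commutes with $J$.
\item $H$ commutes with $\Delta$. Indeed the Hodge Laplacian commutes with $\partial\partial_J$, and agrees with the connection Laplacian on $(2,0)$-forms.
\item $\operatorname{div}H\psi=d\Delta\psi$. The term $\mathbf q=1$ gives $d\Delta\psi$, and the other three are contractions of Ricci forms. Thus $\operatorname{div}\Psi=\frac14df$.
\end{enumerate}
Let $k$ be a positive solution of the heat equation and $u=\log k$, so that $(\partial_t-\Delta)u=|\nabla u|^2$. By (1) and (2), for a unit vector $\xi$,
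$$\big((\partial_t-\Delta-2\nabla_{\nabla u})Hu\big)(\xi,\xi)=2\sum_{\mathbf q}|\nabla_{\mathbf q\xi}\nabla u|^2\geq\tfrac12Hu(\xi,\xi)^2.$$
The maximum principle for the least eigenvalue gives $Hu\geq-\frac2tg$. By translating time, this also holds for the heat kernel $k$ based at $x$. Now $\Hess k\geq k\Hess u$, and $\langle\Psi,\Hess u\rangle=\frac14\langle\Psi,Hu\rangle$. By (3),
$$\partial_tP_tf(x)=\int f\Delta k=4\int\langle\Psi,\Hess k\rangle\geq-\frac2tP_tf(x).\qedhere$$
\end{proof}

For the rest of this section $f=|R|^2=\tr\Theta$.

\begin{lemma}\label{lem:reg}
Let $\Lambda=|R|(x)>0$. Then $P_tf\geq ct^{-2}$ on $B(x,\Lambda^{-1/2})$ for all $t\geq2/\Lambda$.
\end{lemma}
\begin{proof}
If $|R|>4\Lambda$ at some point of $B(x,\Lambda^{-1/2})$, move to that point and repeat. We stop at a point $y$ with $d(x,y)\leq2\Lambda^{-1/2}$ and $\Lambda'=|R|(y)\geq\Lambda$, such that $|R|\leq4\Lambda'$ on $B(y,\Lambda'^{-1/2})$. The local derivative estimate for Ricci-flat metrics gives $|R|\geq\Lambda'/2$ on $B(y,c\Lambda'^{-1/2})$. By (L1) and volume comparison, $P_{1/\Lambda'}f(y)\geq c\Lambda'^2$. Lemma~\ref{lem:mono} gives $P_tf(y)\geq ct^{-2}$ for $t\geq1/\Lambda$. Now apply (L2).
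\end{proof}

\subsection{Bounding diameter and curvature}

\begin{proof}[Proof of Theorem~\ref{C}]
In this proof constants may depend on the bound for $\En$. We use
\begin{equation}\label{eq:green}
-4\phi=\int_0^\infty(P_tf-4n)\,dt.
\end{equation}

\textbf{Step I: an $L^3$ bound.} The operator $P_t$ is positive on $L^2$, so
$$16\|\nabla\phi\|_2^2=\int_0^\infty\langle P_t(f-4n),f-4n\rangle\,dt\geq\int_0^1\langle P_tf,f\rangle\,dt-16n^2.$$
By Lemma~\ref{lem:reg}, $\int_0^1P_tf\,dt\geq c|R|$ wherever $|R|\geq4$. With \eqref{eq:en} this gives $\|R\|_3\leq C$.

\textbf{Step II: the diameter.} The first eigenvalue $\lambda$ of $-\Delta$ satisfies Cheng's bound $\lambda\leq C/D^2$. It suffices to bound $\lambda$ below, and we may assume $\lambda\leq1$. Scale an eigenfunction $u$ so that $\sup|u|=\lambda^{-1/2}$. The standard gradient estimate $|\nabla u|^2+\lambda u^2\leq\lambda\sup u^2$ gives $|\nabla u|\leq1$. So $|u|\geq\frac12\lambda^{-1/2}$ on a ball of radius $cD$, and $\|\nabla u\|_2^2=\lambda\|u\|_2^2\geq c$.

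Put $A=\Hess u$. Bochner's formula gives $\|A\|_2^2\leq\lambda$. Integrating each of the four terms of $H\phi(\nabla u,\nabla u)$ by parts once,
\begin{equation}\label{eq:lower}
\int\Theta(\nabla u,\nabla u)\,d\mu\geq\|\nabla u\|_2^2-C\|\nabla\phi\|_2\|A\|_2\geq c-C\lambda^{1/2}.
\end{equation}
We now bound the same integral above. Integration by parts and $|\nabla u|\leq 1$ give $\|A\|_4^2\leq C\|\nabla A\|_2$. Since $\Delta A=-\lambda A+R*A$, we also have $\|\nabla A\|_2^2\leq1+C\|R\|_2\|A\|_4^2$. So $\|A\|_4\leq C$, and interpolation gives $\|A\|_3^2\leq C\lambda^{1/3}$. Regard $A$ as a vector valued one-form. Then $d^\nabla A=R(\cdot,\cdot)\nabla u$, whose squared norm is $\Theta(\nabla u,\nabla u)$. As $R$ is divergence free, a further integration by parts gives
$$\int\Theta(\nabla u,\nabla u)\,d\mu\leq C\int|R||A|^2d\mu\leq C\|R\|_3\|A\|_3^2\leq C\lambda^{1/3}.$$
Comparing with \eqref{eq:lower} gives $\lambda\geq c$, and so $D\leq C$.

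\textbf{Step III: the curvature.} Suppose $\Lambda=|R|(x)$ is large, and put $B=B(x,\Lambda^{-1/2})$. By \eqref{eq:green}, (L3) and Lemma~\ref{lem:reg}, we have $\phi\leq C$ on $X$ and $\phi\leq-3s$ on $B$, where $s=c_0\Lambda$ for a constant $c_0>0$.

On a compact hyperk\"ahler manifold, every smooth positive probability measure is $\MA(\psi)$ for a smooth $\psi$ with $g+H\psi>0$ \cite[Theorem~1.1]{DS23}. Choose such a $\psi$ of mean zero, with $\MA(\psi)\geq\mu/(2\mu(B))$ on $B$. Formula \eqref{eq:green} holds for $\psi$ and $f_\psi=\tr(g+H\psi)$, so $\psi\leq C$. Lemma~\ref{lem:mono} and (L3) give $P_tf_\psi\leq Ct^{-2}$ for $t\leq1$, and hence $P_{1/\Lambda}\psi(x)\geq-C\Lambda$. By (L1), $\psi\geq-C\Lambda$ on at least half of $B$.

Choose a constant $\eps\in(0,1]$ with $\eps\psi\geq-s$ on this half. Let $\chi$ be non-increasing, equal to $1$ on $(-\infty,-2s]$ and to $0$ on $[-s,\infty)$. We have $\MA(\eps\psi)\geq\eps^n\MA(\psi)$, so \eqref{eq:ibp} and \eqref{eq:en} give
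$$\frac{\eps^n}4\leq\int\chi(\phi-\eps\psi)\MA(\eps\psi)\leq\int\chi(\phi-\eps\psi)\MA(\phi)\leq\int_{\{\phi\leq C-s\}}\MA(\phi)\leq\frac Cs.$$
Therefore $\Lambda\leq C$.
\end{proof}

\section{The energy in families}\label{sec:ineq}

Fix $V\subset H^2(X,\R)$ of signature $(3,1)$ containing the period plane of a normalised metric. Identify $\Hy$ with the space of negative lines $x\subset V$, with its metric of curvature $-1$. Near the given point, the local Torelli theorem and Yau's theorem provide a smooth family of normalised metrics with period planes $x^\perp$.

A \textit{framed family} $\pi\colon Q\to B$ is the pullback of this family along a smooth map $B\to\Hy$, with a smooth choice on each fibre of a hyperk\"ahler triple for some constant multiple $g$ of the metric. Write $\cV$ for the vertical tangent bundle. On each fibre let $F$ be the harmonic form with class in $x$ and $q(F)=-q(\omega_I)$, the sign being chosen continuously. Then $F=g(\Phi\cdot,\cdot)$, where $\Phi$ is skew and commutes with $I,J,K$.

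\subsection{Harmonic lifts}
Lie derivatives of fibrewise forms are understood as fibrewise forms.

\begin{lemma}\label{lem:lift}
Each vector field on $B$ has a unique lift $v$ such that $\Lie_v\omega_I$, $\Lie_v\omega_J$ and $\Lie_v\omega_K$ are harmonic. These lifts preserve $\mu$, and the horizontal distribution they define is pulled back from $\Hy$.
\end{lemma}
\begin{proof}
For any lift, $\Lie_v\sigma$ is closed of type $(2,0)+(1,1)$. It therefore differs from a harmonic form by $d(\iota_Y\sigma)$ for a real vertical field $Y$, which is unique because $H^{1,0}(X)=0$. So exactly one lift makes $\Lie_v\sigma$ harmonic. The $(2,0)$ and $(0,2)$ parts of $\Lie_v\omega_I$ are obtained from $\Lie_v\sigma$ by parallel linear maps, and so are harmonic. The $(1,1)$ part is then closed. It has constant trace because $\omega_I^{2n}$ is a fixed multiple of $\sigma^n\bar\sigma^n$, so it is harmonic too. Thus $\Lie_v\omega_I^{2n}$ is a constant multiple of $\omega_I^{2n}$. Finally, harmonicity is unaffected by rotating and rescaling the triple.
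\end{proof}

Define one-forms $b_I,b_J,b_K$ on $B$ by letting $b_A(v)$ be the coefficient of $F$ in $\Lie_v\omega_A$. The other components of $\Lie_v\omega_A$ are an infinitesimal scaling and rotation of the triple. Hence
$$\Lie_v\omega_A=\omega_A(S_v\cdot,\cdot)+\omega_A(\cdot,S_v\cdot),\qquad S_v=r(v)-\tfrac12\big(b_I(v)I+b_J(v)J+b_K(v)K\big)\Phi,$$
where $r$ is a quaternion valued one-form on $B$. Extend the fibrewise Levi-Civita connection on $\cV$ by $\nabla'_vY=[v,Y]+S_vY$. The connection $\nabla'$ preserves $g,I,J,K$.

\begin{lemma}\label{lem:chern}
Suppose $B$ has a complex structure, also written $I$, for which $[\sigma]\colon B\to V_\C$ is holomorphic.
\begin{enumerate}[leftmargin=*]
\item The induced almost complex structure on $Q$ is integrable, and $b_J=b_K\circ I$.
\item The Chern connection of $(\cV,g)$ is $\nabla=\nabla'-\frac12(b_I\circ I)\Phi$. In particular $\sigma^{-1}$ is holomorphic.
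\item Let $\cR$ be the curvature of $\nabla$. For $v$ horizontal and $e$ vertical, $\cR(v,e)$ depends only on the fibre, on $e$, and on the numbers $b_I(v),b_J(v),b_K(v),b_I(Iv)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\bar v$ be the lift of an antiholomorphic coordinate field. Then $\Lie_{\bar v}\sigma$ is harmonic and exact, so it vanishes. Its coefficient of $F$ gives $b_J=b_K\circ I$. The field $\bar v$ preserves $\cV^{0,1}=\ker\sigma$. The bracket $Y$ of two such lifts is vertical with $d(\iota_Y\sigma)=0$, so it lies in $\cV^{0,1}$. This proves (1).

For a section $Y$ of $\cV^{1,0}$ we have $\nabla'_{\bar v}Y=[\bar v,Y]^{1,0}+(S_{\bar v}Y)^{1,0}$. The term $r(\bar v)$ contributes nothing, because the coefficient of $\sigma$ in $\Lie_{\bar v}\sigma$ is zero. So $\nabla'_{\bar v}=\bar\partial_{\bar v}-\frac i2b_I(\bar v)\Phi$. As $I\bar v=-i\bar v$, this says $\nabla_{\bar v}=\bar\partial_{\bar v}$. Since $\nabla$ preserves $g$ and $\sigma$, we obtain (2).

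Finally, $\cR(v,e)$ is the variation of the Levi-Civita connection along $v$, evaluated on $e$, minus $\nabla_e(S_v-\frac12b_I(Iv)\Phi)$. The variation is a linear expression in the vertical derivative of $\Lie_vg=S_v+S_v^t$. The term $r(v)$ is parallel on each fibre, so it drops out. This proves (3).
\end{proof}

\subsection{The height density}
Fix a normalised metric $g$ with complex structure $I$, and put $\ell=[\omega_I]$. The lines orthogonal to $\ell$ form a hyperbolic plane $\Hy_\ell\subset\Hy$. It is the period domain of $\ell^\perp$, and we write $dA$ for its area form. By Lemma~\ref{lem:chern} it locally carries a holomorphic family. The Ricci-flat forms $\omega$ in the constant class $\ell$ are normalised, and harmonic lifts preserve them.

Let $v_1$ and $v_2=Iv_1$ be lifts of an orthonormal frame of $\Hy_\ell$. The vertical part of $[v_1,v_2]$ preserves $\omega$, and $b_1(X)=0$. So there is a unique function $\kappa$ with
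\begin{equation}\label{eq:kappa}
I[v_1,v_2]^{\mathrm{vert}}=\nabla\kappa,\qquad\int\kappa\,d\mu=0.
\end{equation}
Let $\cR$ be the curvature from Lemma~\ref{lem:chern}, for a framing with $[\omega_I]$ proportional to $\ell$. Such a framing has $b_I=0$.

\begin{definition}\label{def:h}
The \textit{height density} is
$$\hd(g,I)=\int\Big(\sum_e|\cR(v_1,e)|^2+\kappa\Delta\phi\Big)d\mu=\int\Big(\sum_e|\cR(v_1,e)|^2+\tfrac14\kappa|R|^2\Big)d\mu.$$
\end{definition}

It is a smooth function of $(g,I)$. Extend $\omega$ by zero on horizontal vectors, and put $\rho=\omega+\kappa\,dA$. Let $c_2(g)$ be the second Chern form of the relative tangent bundle with the normalised metrics.

\begin{lemma}\label{lem:h}
\begin{enumerate}[leftmargin=*]
\item The form $\rho$ is the unique closed real $(1,1)$-form which restricts to $\omega$ on the fibres and has $\pi_*\rho^{2n+1}=0$.
\item $\pi_*(c_2(g)\wedge\rho^{2n-1})=a_n\vol(X)\,\hd\,dA$ for a dimensional constant $a_n>0$.
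\item $\hd\geq-C\diam(X)^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Closedness of $\rho$ is equivalent to $\Lie_{v_i}\omega=0$ together with \eqref{eq:kappa}. The difference of two forms as in (1) vanishes on fibres. Its mixed components are closed forms of type $(1,0)$ or $(0,1)$ on the fibres, and so vanish. The difference is then pulled back from the base, and the last condition forces it to be zero.

The curvature of the normalised metrics differs from $\cR$ by a scalar form pulled back from a curve. Hence $16\pi^2c_2(g)=-\langle\cR\wedge\cR\rangle$. The vertical part of $\cR$ is primitive. Expanding, the coefficient of $dA\wedge d\!\vol$ in $-\langle\cR\wedge\cR\rangle\wedge\rho^{2n-1}/(2n-1)!$ is $2\sum_e|\cR(v_1,e)|^2+\frac12\kappa|R|^2$. This proves (2).

By (1), $\kappa$ is the geodesic curvature of the fibrewise Ricci-flat form. It is known that $-\Delta\kappa$ is a positive multiple of the squared norm of the harmonic Kodaira--Spencer form, minus its mean \cite{BCS20}. Here this reads $-\Delta\kappa=c(|F|^2-\|F\|_2^2)$, and $\|F\|_2=\|\omega\|_2$. So $\Delta\kappa\leq C$, and (L3) gives $\kappa\geq-C\diam(X)^2$. This proves (3).
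\end{proof}

\subsection{A hypercomplex total space}

\begin{proof}[Proof of Theorem~\ref{D}]
\textbf{Step I: the base.} At the given point put $s=[\sigma]$ and $e_\pm=[F]\pm[\omega_I]$. For $(z,w)$ in a small neighbourhood $B$ of $(0,1)\in\C^2$, set
$$[\sigma](z,w)=w(s-ze_-),\qquad2[\omega_I](z,w)=e_+-z\bar s-\bar zs+(|z|^2-|w|^2)e_-.$$
The three real classes so defined are orthogonal, and their common square is $|w|^2$ times its value at $(0,1)$. Their orthogonal complement is spanned by $e_+-z\bar s-\bar zs+(|z|^2+|w|^2)e_-$. We thus obtain a framed family $Q\to B$ whose metrics are $|w|$ times the normalised ones. The map $B\to\Hy$ is $(z,w)\mapsto(z,|w|)$ in upper half-space coordinates. At $(0,1)$ we have
\begin{equation}\label{eq:b}
b_I=-d\operatorname{Re}w,\qquad b_J+ib_K=-dz.
\end{equation}

Give $B$ the flat hyperk\"ahler structure with the standard K\"ahler form $\omega_B$ and with $\sigma_B=-i\,dz\wedge dw$. For $\zeta\in\C$ put $z_\zeta=z+\zeta\bar w$ and $w_\zeta=w-\zeta\bar z$. Direct expansion gives
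\begin{align*}
\sigma_B+2\zeta\omega_B-\zeta^2\bar\sigma_B&=-i\,dz_\zeta\wedge dw_\zeta,\\
[\sigma+2\zeta\omega_I-\zeta^2\bar\sigma]&=\zeta e_+-\zeta z_\zeta\bar s+w_\zeta s-z_\zeta w_\zeta e_-.
\end{align*}
So the hypothesis of Lemma~\ref{lem:chern} holds for each of $I$, $J$ and $K$, and $Q$ is hypercomplex. Part (1) of that lemma and its cyclic permutations give $b_I\circ I=b_J\circ J=b_K\circ K$. By part (2) the three Chern connections on $\cV$ coincide. Their curvature $\cR$ is therefore of type $(1,1)$ for all three structures.

Lemma~\ref{lem:closed} now extends the fibrewise forms $\Theta$ to a closed non-negative form $\Theta$ on $Q$. Define $\phi$ on each fibre by \eqref{eq:theta}, and put $\Theta'=\Theta-H\phi$, with $H$ taken on $Q$. This form is closed and restricts to $\beta g$ on the fibres.

\textbf{Step II: integration over the fibres.} For a $(2n+k,0)$-form $\gamma$ on $Q$, define a $(k,0)$-form on $B$ by $\pi_\sharp\gamma=\pi_*(\gamma\wedge\bar\sigma^n)$, where $\bar\sigma$ is extended by zero on horizontal vectors. The relative form $\bar\sigma^n$ is antiholomorphic, so $\pi_\sharp$ commutes with $\partial$. It also commutes with $\gamma\mapsto\overline{J\gamma}$, and hence with $\partial_J$. Write $\Omega=\Omega_\Theta$ and $\Omega'=\Omega_{\Theta'}$. Then
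$$\pi_\sharp(\Omega^{n+1}-\Omega'^{\,n+1})=\partial\partial_J\,\pi_\sharp\Big(\phi\sum_{j=0}^n\Omega^j\wedge\Omega'^{\,n-j}\Big).$$
Multiplying a metric by $|w|$ divides each of $\Theta$, $\beta g$ and $\phi$ by $|w|$. Let $\nu>0$ be the value of $\int\sigma^n\bar\sigma^n$ for normalised metrics. The function being differentiated on the right is then $-(n+1)\nu\,\En/|w|$. Also $\partial\partial_Ju=(\Delta_Bu)\sigma_B$ for functions on $B$, and
$$\Delta_B(\En/|w|)=|w|^{-3}(\Delta_{\Hy}\En+\En).$$

Now work over $(0,1)$, and let $v_1$ be the lift of $\partial/\partial\operatorname{Re}z$. Since $\Theta\geq0$, the form $\pi_\sharp\Omega^{n+1}$ is a non-negative multiple of $\sigma_B$. Let $v'$ be the lift of the same vector which is $\Theta'$-orthogonal to the fibre. Then $\Omega'^{\,n+1}=(n+1)\Theta'(v',v')\,\sigma^n\wedge\sigma_B$. We have $\Theta'(v',v')\leq\Theta'(v_1,v_1)$, because $\Theta'$ is positive on the fibre. Therefore
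\begin{equation}\label{eq:main}
\Delta_{\Hy}\En+\En\leq\int\big(\Theta(v_1,v_1)-H\phi(v_1,v_1)\big)\,d\mu.
\end{equation}

\textbf{Step III: the right hand side.} Put $v_2=Iv_1$, $v_3=Jv_1$ and $v_4=Kv_1$. By \eqref{eq:H},
$$H\phi(v_1,v_1)=\sum_{a=1}^4v_av_a\phi+d\phi\big(I[v_1,v_2]+I[v_3,v_4]\big).$$
The first sum integrates to zero, because the lifts preserve $\mu$ and $\phi$ has mean zero on every fibre. The two brackets are values of the curvature of the horizontal distribution, which is pulled back from $\Hy$. The $w$-plane maps to a line in $T\Hy$, so $[v_3,v_4]=0$. By \eqref{eq:b}, $v_1$ and $v_2$ map to an oriented orthonormal basis of $T\Hy_\ell$, so $I[v_1,v_2]=\nabla\kappa$. Hence $-\int H\phi(v_1,v_1)\,d\mu=\int\kappa\Delta\phi\,d\mu$.

Finally $b_I(v_1)=b_I(Iv_1)=0$. By Lemma~\ref{lem:chern}(3), $\cR(v_1,e)$ is the same as in the family over $\Hy_\ell$. So the right hand side of \eqref{eq:main} is $\hd(g,I)$.
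\end{proof}

\section{Trianalytic subvarieties and Seshadri constants}\label{sec:sesh}

Let $g$ be normalised. A complex structure $I$ in its twistor sphere is \textit{generic} if every rational Hodge class on $(X,I)$ is $\Sp(1)$-invariant. This excludes only countably many $I$. We use two theorems of Verbitsky \cite{Ver95,Ver99}. For generic $I$, every irreducible subvariety $Z\subset(X,I)$ is trianalytic. Its normalisation $\widetilde Z$ is smooth, and $\widetilde Z\to X$ is a totally geodesic immersion compatible with $I,J,K$. We call such a map a \textit{hyperk\"ahler immersion}. In particular $\mult_yZ$ is the number of preimages of $y$ in $\widetilde Z$.

Quaternionic Hessians restrict along hyperk\"ahler immersions. So for any such immersion of a compact manifold $Z$, equation \eqref{eq:theta} gives
\begin{equation}\label{eq:mean}
\frac1{\vol Z}\int_Z\tr(\Theta|_Z)=\dim_\R Z.
\end{equation}

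\subsection{Trianalytic tori}
The Hitchin--Sawon formula says nothing about flat tori. For these we use an algebraic fact about cubics. Let $\mathbb E$ be a Hermitian vector space with a complex symplectic form $\sigma$ and an antilinear map $j$, such that $j^2=-1$ and $\sigma(a,jb)=\langle a,b\rangle$. For a cubic form $f$ on $\mathbb E$ put $f^\dagger(a)=\overline{f(ja)}$.

\begin{lemma}\label{lem:cubic}
If the Poisson bracket $\{f,f^\dagger\}$ vanishes, then $f=0$.
\end{lemma}
\begin{proof}
Regard $f$ as a symmetric trilinear form. Define a commutative product by $\sigma(a\circ b,u)=f(a,b,u)$, and define $a*b$ in the same way from $f^\dagger$. Then $a*b=-j(ja\circ jb)$. The hypothesis and its derivative say that for all $a$,
\begin{equation}\label{eq:comm}
\sigma(a\circ a,a*a)=0,\qquad a\circ(a*a)=a*(a\circ a).
\end{equation}
Suppose $f\neq0$. After scaling, $|f|$ attains its maximum on the unit sphere at a vector $v$ with $f(v)=1$. The first and second order conditions give $f(v,v,u)=0$ and $|f(v,u,u)|\leq\frac12|u|^2$ for $u\perp v$. Hence
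$$v\circ v=-jv,\qquad|v\circ u|\leq\tfrac12|u|\quad\text{for }u\perp v.$$
Put $p=v\circ jv$ and $r=jv\circ jv$. Then $v*v=-jr$, $v*jv=jp$ and $jv*jv=-v$. Substitute $a=xv+y\,jv$ in the first equation of \eqref{eq:comm}. The coefficient of $x^4$ gives $jr\perp v$, and the coefficient of $x^2y^2$ gives $4|p|^2=1+|r|^2$. The second equation at $a=v$ gives $v\circ jr=jp$. So $4|p|^2\leq|r|^2$, which is a contradiction.
\end{proof}

\begin{lemma}\label{lem:torus}
Let $T\to X$ be a hyperk\"ahler immersion of a torus of positive dimension. Then $c_2(X)|_T\neq0$ in $H^4(T,\R)$.
\end{lemma}
\begin{proof}
Suppose not. The curvature of $TX|_T$ is primitive of type $(1,1)$, so the Chern--Weil formula shows that $TX|_T$ is flat. Write $T_\C X=\mathbb E\otimes\C^2$ and $T_\C T=\mathbb E_T\otimes\C^2$. The Bianchi identities say that $R$ is a section of $\Sym^4\mathbb E^*$ and that $\nabla R$ is a section of $\Sym^5\mathbb E^*\otimes(\C^2)^*$. For constant $u\in\mathbb E_T$, put $f_u=R(u,\cdot,\cdot,\cdot)$. This is a section of the flat unitary bundle $\Sym^3\mathbb E^*|_T$, and
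$$\nabla_{u\otimes h}f_{u'}=\nabla_{u'\otimes h}f_u\qquad\text{for all }h\in\C^2.$$
Expand in Fourier modes. A non-zero real frequency has two linearly independent components $\xi_1,\xi_2\in\mathbb E_T^*$. The corresponding coefficient $\hat f$, viewed as a one-form on $\mathbb E_T$, satisfies $\xi_1\wedge\hat f=\xi_2\wedge\hat f=0$, and so vanishes. Hence every $f_u$ is parallel.

Regard $R$ as a $(0,1)$-form with values in cubic forms. Its Poisson bracket with itself is $\bar\partial$-exact; this is the Jacobi identity for the Atiyah class \cite{Kap99}. On $T$ the bracket is also parallel, so it is zero. Thus the $f_u$ Poisson commute. Since $R$ is real, $f_u^\dagger=\pm f_{ju}$, and Lemma~\ref{lem:cubic} gives $f_u=0$ for all $u$. Then $\Theta|_T=0$, contradicting \eqref{eq:mean}.
\end{proof}

\subsection{Volumes and multiplicities}
From now on $I$ is generic.

\begin{proposition}\label{prop:vol}
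Every irreducible subvariety $Z\subset(X,I)$ of positive dimension has $\vol Z\geq c$. The holonomy group of $\widetilde Z$ has at most $C$ components.
\end{proposition}
\begin{proof}
By the decomposition theorem \cite{Bea83}, the universal cover of $\widetilde Z$ is $\R^{4t}\times Z_0$, where $Z_0$ is a product of IHS manifolds $Z_i$. Finite subgroups of $\operatorname{GL}_{4t}(\mathbb Z)$ have bounded order. So there is a cover $Z'\to\widetilde Z$ of degree at most $C$ whose fundamental group preserves each $Z_i$ and acts on $\R^{4t}$ by translations. The holonomy group of $Z'$ is a product of groups $\Sp(k_i)$, which proves the second claim.

A symplectic automorphism of $Z_i$ has a fixed point, by the holomorphic Lefschetz formula. Hence $\pi_1(Z')$ acts faithfully on $\R^{4t}$, and $Z'$ is a $Z_0$-bundle over a flat torus $A$. It has volume $\vol A\cdot\vol Z_0$, and has a finite cover of the form $T\times Z_0$. The intrinsic curvature of $Z_i$ has squared norm at most $\tr(\Theta|_{Z_i})$. So $\beta(Z_i)\leq1$ by \eqref{eq:mean}, and $\vol Z_i\geq c$ by \eqref{eq:vol}. It remains to bound $\vol A$ when $t>0$.

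Let $\gamma\in H^4(A,\Q)$ be the pushforward of the product of $c_2(X)$ with the top relative Todd class of $Z'\to A$. Its denominator is bounded. Regarded as a constant four-form on $\R^{4t}$, it equals $\chi(\mathcal O_{Z_0})\,c_2(X)|_T$. So $\gamma$ is $\Sp(1)$-invariant, and $|\gamma|\leq C$ by \eqref{eq:mean} for $T$. It is non-zero by Lemma~\ref{lem:torus}.

We claim that $\gamma$ is semistable for $\operatorname{SL}_{4t}$. If not, Kempf's theorem \cite{Kem78} gives a one-parameter subgroup, defined over $\Q$, which sends $\gamma$ to zero and whose parabolic subgroup contains the stabiliser of $\gamma$. Its highest weight space in $\R^{4t}$ is rational and $\Sp(1)$-invariant, and $\gamma$ vanishes on it. The corresponding subtorus of $T$ contradicts Lemma~\ref{lem:torus}.

So one of a fixed finite set of homogeneous invariant polynomials with integer coefficients is non-zero on $\gamma$. Say it has degree $m>0$. Its absolute value is at least $c$ in a lattice basis, and at most $C$ in an orthonormal basis. The ratio of these two values is $(\vol A)^{m/t}$. Hence $\vol A\geq c$.
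\end{proof}

\begin{lemma}\label{lem:mult}
Let $Y\subset(X,I)$ be an irreducible subvariety. For almost every $y\in Y$, every irreducible subvariety $Z\subset Y$ satisfies $\mult_yZ\leq C$.
\end{lemma}
\begin{proof}
The normalisations of the subvarieties of $\widetilde Y$ form countably many smooth families. By Sard's theorem we may take $y$ to be a smooth point of $Y$ which is a regular value of all their evaluation maps. If $y\in Z$, the normal bundle of $\widetilde Z\to\widetilde Y$ is then generated, at a point over $y$, by holomorphic sections coming from deformations. This bundle has zero mean curvature, so its holomorphic sections are parallel.

We can therefore choose a subfamily whose evaluation map is a local isomorphism near $\widetilde Z$. Pull back the metric to its total space. The fibres are totally geodesic, and the orthogonal lifts $\xi,\xi'$ of vector fields on the base are parallel along them. For vertical $U$ this gives $\langle\nabla_\xi U,\xi'\rangle=\langle\nabla_U\xi,\xi'\rangle=0$. So the vertical distribution is parallel. The metric is real analytic, so the tangent space to each branch of $Z$ at $y$ is invariant under the restricted holonomy group of $\widetilde Y$.

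Parallel transport along paths in $\widetilde Z$ shows that these tangent spaces lie in one orbit of the full holonomy group. By Proposition~\ref{prop:vol} there are at most $C$ of them. A totally geodesic branch is determined by its tangent space.
\end{proof}

\subsection{Seshadri constants}
The Seshadri constant $\eps=\eps(\omega_I,y)$ is the largest number for which $[\omega_I]-\eps E$ is nef on the blowup of $y$. A nef class which is not K\"ahler has volume zero on some subvariety \cite{DP04}. So there is an irreducible $Z\ni y$ of dimension $d>0$ with
$$\int_Z\omega_I^d=\eps^d\mult_yZ.$$
We call $Z$ a \textit{Seshadri subvariety} at $y$. For a closed positive $(1,1)$-current $\Upsilon$, write $\nu(\Upsilon,y)$ for its Lelong number at $y$, and $\nu(\Upsilon,Z)$ for its generic Lelong number along $Z$.

\begin{lemma}\label{lem:diff}
Let $Z\neq X$ be a Seshadri subvariety at $y$, and let $\eta>0$. For all $I'$ in a neighbourhood of $I$, every closed positive current $\Upsilon\in[\omega_{I'}]$ on $(X,I')$ satisfies
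$$\nu(\Upsilon,y)\leq(1+\eta)\,\nu(\Upsilon,Z)+\eps+\eta.$$
\end{lemma}
\begin{proof}
Let $\widehat Z$ be the blowup of $\widetilde Z$ at the $N=\mult_yZ$ points over $y$, with exceptional divisor $E$. Let $\cN$ be the normal bundle of $\widetilde Z$. Fix $\eps'<\eps$ close to $\eps$, and a K\"ahler form $\alpha\in[\omega_I]-\eps'E$ on $\widehat Z$.

Every line bundle on $(\widetilde Z,I)$ has $\omega_I$-degree zero. Indeed, the pushforward of its Chern class to $X$ is $\Sp(1)$-invariant, while $d-1$ is odd and some element of $\Sp(1)$ sends $\omega_I$ to $-\omega_I$. So the stable summands of the polystable bundle $\cN$ have no subsheaves of intermediate rank. Their pullbacks to $\widehat Z$ are therefore $\alpha$-stable of degree zero. By \cite{UY86}, the pullback of $\cN$ has a metric with zero $\alpha$-mean curvature. Deform $\widehat Z$, $\alpha$ and this metric continuously with $I'$. The mean curvature is then $o(1)$ as $I'\to I$.

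In this proof we divide $dd^c$ by $2\pi$, and write $\Upsilon=\omega_{I'}+dd^cu$. By Demailly's approximation theorem \cite{Dem92} we may assume that locally $u=\frac1{2m}\log\sum|g_i|^2+O(1)$ with $g_i$ holomorphic. Put $k=\nu(\Upsilon,y)$ and $j=\nu(\Upsilon,Z)$. Consider the deformation to the normal cone of a branch of $Z$, with parameter $t$. The $\omega_{I'}$-plurisubharmonic function $u-j\log|t|$ is locally bounded above, so it extends over $t=0$. Its restrictions to $t=0$ glue to an $\omega_{I'}$-plurisubharmonic function $\hat u\not\equiv-\infty$ on the total space of $\cN$, with $\hat u(t\xi)=\hat u(\xi)+j\log|t|$.

Define $v(z)=\max_{|\xi|=1}\hat u(z,\xi)$ on $\widehat Z$. At a maximising vector, choose a local holomorphic section $s$ through it with $\nabla s(z)=0$. Then $v\geq\hat u\circ s-j\log|s|$, with equality at $z$. It follows that
$$\tr_\alpha(\omega_{I'}+dd^cv)\geq-j\cdot o(1)$$
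in the viscosity sense, and hence as distributions.

The leading terms of the $g_i$ along $Z$ have degree $mj$, and their coefficients vanish to order at least $m(k-j)$ over $y$. So $v-(k-j)\log|s_E|$ is bounded above, where $s_E$ defines $E$. The differential inequality which this function satisfies off $E$ therefore extends across $E$. Integrating it gives
$$\big([\omega_{I'}]-(k-j)E\big)\cdot[\alpha]^{d-1}\geq-j\cdot o(1).$$
Finally $[\omega_{I'}]\cdot[\alpha]^{d-1}=N\eps^d+o(1)$ and $E\cdot[\alpha]^{d-1}=N\eps'^{\,d-1}+o(1)$. All the errors are independent of $\Upsilon$, so the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{F}]
Being K\"ahler is an open condition and $X$ is compact. It therefore suffices to prove the bound for each generic $I$.

\textbf{Step I: Lelong numbers are bounded.} By Proposition~\ref{prop:vol} there is a constant $\eps_0\in(0,1)$ such that $\eps(\omega_I,y)\geq\eps_0$ whenever some Seshadri subvariety at $y$ satisfies the multiplicity bound of Lemma~\ref{lem:mult}. This includes the case $Z=X$. Let $\Upsilon\in[\omega_I]$ be a closed positive current. If $\eps(\omega_I,y)\geq\eps_0$, intersecting with $([\omega_I]-\eps_0E)^{2n-1}$ and using \eqref{eq:vol} gives $\nu(\Upsilon,y)\leq C_0$ for a constant $C_0$.

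Suppose that $\nu=\nu(\Upsilon,x)>C_0+2n$ at some point $x$. By Siu's theorem the sets $\{\nu(\Upsilon,\cdot)\geq\nu-i\}$, for $0\leq i\leq2n$, are proper analytic subsets. Choose irreducible components $Y_0\subset\dots\subset Y_{2n}$ of them. For some $i<2n$ we have $Y_i=Y_{i+1}=:Y$. Choose $y\in Y$ as in Lemma~\ref{lem:mult}, on no other component of the $(i+1)$-st set. Then $\nu(\Upsilon,y)>C_0$, so $\eps(\omega_I,y)<\eps_0$. By Lemma~\ref{lem:diff} with $I'=I$, a Seshadri subvariety $Z$ at $y$ has $\nu(\Upsilon,Z)\geq\nu-i-1$. So $Z\subset Y$, and Lemma~\ref{lem:mult} gives $\eps(\omega_I,y)\geq\eps_0$. This is a contradiction.

Put $\tau=C_0+2n+1$. By weak compactness of currents and upper semicontinuity of Lelong numbers, all Lelong numbers in $[\omega_{I'}]$ are at most $\tau$ for $I'$ near $I$.

\textbf{Step II: counting sections.} Fix $y$ and put $\eps=\eps(\omega_I,y)$. We may assume it has a Seshadri subvariety $Z\neq X$. Take $\eta=\eps/(\tau+1)$ in Lemma~\ref{lem:diff}. The period plane is rational, so we can choose $I'$ arbitrarily near $I$ with $[\omega_{I'}]=r\,c_1(L)$ for an ample line bundle $L$ and some $r>0$.

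Put $M=m/r$. A non-zero section of $L^m$ vanishes at $y$ to order at most $\tau M$, and this exceeds its order along $Z$ by at most $2\eps M$. Choose coordinates at $y$ in which a branch of $Z$ is a coordinate subspace containing the $z_1$-axis. The lowest order term of the section then has degree at most $2\eps M$ in $z_1$. Hence
$$h^0(L^m)\leq(2\eps M+1)(\tau M+1)^{2n-1}.$$
Letting $m\to\infty$ gives $\vol(X)\leq2\eps\tau^{2n-1}$. So $\eps\geq c$ by \eqref{eq:vol}.
\end{proof}

\section{A height inequality for Calabi--Yau families}\label{sec:height}

In this section constants depend on $d$, $v$ and $\eps$, and $\fb$ is the class of a fibre. In Theorem~\ref{E} the morphism $\pi$ is smooth outside a subset of codimension at least three, so $c_2(\cX/S)\cdot L^{d-1}$ is defined.

\subsection{Semipositivity}

\begin{lemma}\label{lem:semi}
Let $\cY\to S$ be a projective morphism from a normal Gorenstein variety onto a smooth projective curve, and let $\cD\geq0$ be a $\Q$-Cartier divisor. Suppose that on a general fibre the pair is log canonical and $K_{\cY}+\cD$ is ample. Then $K_{\cY/S}+\cD$ has non-negative degree on every curve dominating $S$.
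\end{lemma}
\begin{proof}
Take a log resolution $\cY'$, and let $\cD'$ be the horizontal positive part of the crepant pullback of $\cD$. The pair $(\cY',\cD')$ is log canonical. For sufficiently divisible $m$, the direct image of $m(K_{\cY'/S}+\cD')$ is therefore a nef bundle on $S$ \cite[Theorem~1.1]{Fuj17}. Its pullback to $\cY$ maps to $m(K_{\cY/S}+\cD)$, surjectively on the generic fibre. Restrict this map to the curve.
\end{proof}

\subsection{Proof of the inequality}

\begin{proof}[Proof of Theorem~\ref{E}]
Replace $\eps$ by a rational number in $[\eps/2,\eps)$. Ampleness is Zariski open. So all but finitely many fibres are smooth and have $L-\eps E$ ample on the blowup of every point. Call these fibres \textit{good}. On a good fibre, effective $\Q$-divisors in the class of $L$ have multiplicity at most $\tau$ at every point, where $\tau\geq\max(1,v\eps^{1-d})$ is a fixed integer.

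\textbf{Step I: slopes of $L$.} Let $\cD\equiv L-e\fb$ be effective. The pair defined by $\cD/\tau$ is log canonical on a general fibre. By Lemma~\ref{lem:semi} and relative ampleness, $L+(\tau\delta-e)\fb$ is nef. Its top self-intersection is then non-negative, so $e\leq\tau\delta$.

This has two consequences. First, $L^{d+1}=0$ and Riemann--Roch show that such a $\cD$ exists for every rational $e<0$. So $L+\tau\delta\fb$ is nef, and
$$A=L+2\tau\delta\fb$$
is ample. Second, $\mu_{\max}(\pi_*L^m)\leq m\tau\delta$ for large divisible $m$. Indeed, given a semistable subbundle of slope $s$, the image of its $k$-th symmetric power in $\pi_*L^{km}$ has slope at least $ks$. As $k\to\infty$ this produces divisors $\cD$ with $e\to s/m$.

\textbf{Step II: quotients of the cotangent bundle.} Let $\iota\colon\Sigma\to\cX$ be a non-constant map from a smooth projective curve. Assume that its image lies in the smooth locus of $\pi$ and meets a good fibre. Put $a=A\cdot\Sigma>0$. We claim that every line bundle quotient $\mathcal Q$ of $\iota^*\Omega_{\cX/S}$ satisfies
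\begin{equation}\label{eq:quot}
\deg\mathcal Q\geq-C_1a
\end{equation}
for a constant $C_1$, which we may take to be an integer.

Pull the family back to $\Sigma$; the map $\Sigma\to S$ may be constant. The new Hodge bundle has degree $\delta_\Sigma\leq a/\tau$. We also have $L\cdot\Sigma\leq a$ and $\mu_{\max}(\pi_*L^m)\leq ma$. Let $\cY$ be the blowup of the section defined by $\iota$, with exceptional divisor $E$, and put $M=L-\frac\eps2E$.

On a good fibre of $\cY$, the Seshadri constants of $M$ are at least $\eps/4$. Off $E$ this holds because $M-\frac12L$ is nef. At a point of $E$, a curve $\Gamma\not\subset E$ has multiplicity at most $E\cdot\Gamma\leq\frac2\eps M\cdot\Gamma$, while $M|_E$ is $\frac\eps2$ times the hyperplane class.

Let $m$ be large and divisible, and let $\cW$ be the direct image of $mM$ on $\Sigma$. It is the kernel of a generically surjective map from $\pi_*L^m$ to the bundle of jets of order less than $m\eps/2$ along the section. The jet bundle has graded pieces $\iota^*(\Sym^i\Omega_{\cX/S}\otimes L^m)$, each of slope at most $Cma$. Since $\deg\pi_*L^m=O(m^d)$ and $\operatorname{rk}\cW\geq cm^d$, the slope of $\cW$ is at least $-Cma$. On the other hand $\mu_{\max}(\cW)\leq ma$.

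Let $\cW'\subset\cW$ be the part of the Harder--Narasimhan filtration with slopes at least $-bma$, for an integer $b$. The two bounds show that $\cW'$ has corank at most $Cm^d/b$. Put $k=4d/\eps$. On a fixed good fibre, $mM$ separates jets of order $m/k$ at every point, because $1/k<\eps/4$. If all sections in $\cW'$ vanished to order greater than $m/k$ at some point, the corank would be at least $(m/k)^d/d!$. Fix $b\leq C$ large enough to exclude this. The base ideal of $\cW'$ on this fibre then has log canonical threshold at least $k/m$.

The twist of $\cW'$ by a line bundle of degree $(b+1)ma$ is globally generated. Let $\cD$ be $k/m$ times the divisor of a general section. It defines a log canonical pair on the chosen fibre, and hence on a general one. We have
$$K_{\cY/\Sigma}+\cD\equiv kL-(d+1)E+\big(\delta_\Sigma+k(b+1)a\big)\fb,$$
which is ample on a general fibre. The quotient $\mathcal Q$ defines a section of $E\to\Sigma$ on which $-E$ has degree $\deg\mathcal Q$. Applying Lemma~\ref{lem:semi} to this section gives \eqref{eq:quot}.

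\textbf{Step III: Chern classes.} Let $W\subset\cX$ be a general complete intersection surface of large multiples of $A$. It is smooth and lies in the smooth locus of $\pi$. It meets each of the finitely many fibres which are not good in a general complete intersection curve. These fibres are not uniruled, so $\Omega_{\cX/S}$ is nef on those curves by Miyaoka's theorem \cite{Miy87}. On all other curves in $W$ we have \eqref{eq:quot}. So the twisted bundle $\Omega_{\cX/S}\langle C_1A\rangle$ is nef on $W$.

A nef twisted bundle on a surface satisfies $c_2\leq c_1^2$ \cite[Chapter~8]{Laz04}. Expanding this inequality gives
$$c_2(\cX/S)\cdot A^{d-1}\leq C(A^{d+1}+\delta\,\fb\cdot A^d)\leq C\delta.$$
Finally $c_2\cdot L^{d-2}\geq0$ on a smooth fibre, by Yau's theorem. So $c_2(\cX/S)\cdot L^{d-1}\leq c_2(\cX/S)\cdot A^{d-1}$.
\end{proof}

\section{Averaging over a moduli space without boundary}\label{sec:avg}

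Assume now that $b_2=4$ and that $q$ is anisotropic, and take $V=H^2(X,\R)$.

\subsection{The moduli space of metrics}
Fix a component $\mathfrak M$ of the moduli space of marked deformations of $X$. We use the following facts \cite{Huy99,Ver13,Mar11}. The period map of $\mathfrak M$ is surjective. A period with trivial N\'eron--Severi group has a unique preimage, whose K\"ahler cone is the whole positive cone. Two points of $\mathfrak M$ with the same period and a common K\"ahler class coincide. The monodromy group has finite index in the orthogonal group of $H^2(X,\mathbb Z)$.

Choose a torsion-free subgroup $\Gamma\subset\SO^\circ(V)$ of finite index in the monodromy group. Since $q$ is anisotropic, $\Gamma\backslash\Hy$ is compact. Let $U\subset\Hy$ be the set of $x$ for which $x^\perp$ is the period plane of a hyperk\"ahler metric on a member of $\mathfrak M$. It is open and $\Gamma$-invariant. If $x$ is irrational, a very general two-plane in $x^\perp$ has trivial N\'eron--Severi group. So $x\in U$, and the normalised metric at $x$ is unique.

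Thus $U$ has countable complement, and by continuity $\En$ is a well-defined smooth function on $\Gamma\backslash U$. Likewise $\hd$ is a smooth function on its unit tangent bundle, where $I$ corresponds to the direction of $[\omega_I]\in x^\perp\cong T_x\Hy$.

\begin{lemma}\label{lem:below}
The function $\hd$ is bounded below, by a constant which may depend on the deformation class.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:h}(3) it suffices to bound the diameter; compare \cite{Tos09}. By cocompactness and continuity we need only consider metrics $g_i$ at irrational points $x_i$ converging to some $x\in\Hy$. Choose very general oriented two-planes in $x_i^\perp$ converging to one in $x^\perp$. The limit is the period of some $X_0\in\mathfrak M$. For large $i$, the metric $g_i$ is then K\"ahler on a fibre of the Kuranishi family of $X_0$, and its class is bounded.

Choose smoothly convergent reference K\"ahler metrics $g_i'$ on these fibres. The volume forms of $g_i$ and $g_i'$ are uniformly comparable, and $\int\tr_{g_i'}g_i$ is bounded because it is cohomological. The segment inequality for $g_i'$ now bounds the mean $g_i$-distance between two points. By volume comparison, this mean is at least $c\diam(g_i)$.
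\end{proof}

\subsection{Families over Shimura curves}
Let $(X',L')$ be a polarised member of $\mathfrak M$, and put $\ell=c_1(L')$. The stabiliser $\Gamma_\ell$ acts cocompactly on $\Hy_\ell$. The next lemma is a global form of the smooth filling theorem of \cite{KLSV18}.

\begin{lemma}\label{lem:family}
There is a smooth proper family $\pi\colon\cX\to S$ of IHS manifolds over a connected compact curve, with a line bundle $L$, such that:
\begin{enumerate}[leftmargin=*]
\item The pair $(X',L')$ is a fibre, and the period map $S\to\Gamma_\ell\backslash\Hy_\ell$ is finite.
\item The bundle $L$ is relatively semiample and big on each fibre. It is relatively ample over the complement $S^\circ$ of a finite set.
\end{enumerate}
\end{lemma}
\begin{proof}
The Hilbert scheme gives a smooth polarised family through $(X',L')$ over a smooth affine curve, with non-constant period. After a finite cover its monodromy lies in $\Gamma_\ell$. The curve $\Gamma_\ell\backslash\Hy_\ell$ is compact and hyperbolic, so the period map extends over the punctures and lifts to $\Hy_\ell$ near each of them.

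At a puncture choose $X_0\in\mathfrak M$ with the limiting period. After reflections in prime exceptional divisors and a change of birational model, we may assume that $\ell$ is nef on $X_0$ \cite{Mar11,HT09}. Pull back the Kuranishi family of $X_0$ to a disc. By the base point free theorem and Kawamata--Viehweg vanishing, the line bundle of class $\ell$ is relatively semiample near $X_0$. It is ample on fibres of Picard rank one, and hence over a small punctured disc.

Over that punctured disc the two families have isomorphic marked polarised fibres, and the isomorphisms form a finite \'etale cover. After a finite base change which is sufficiently ramified at all the punctures, we can glue.
\end{proof}

\begin{proposition}\label{prop:curve}
Suppose the normalised Ricci-flat metric on $X'$ with class proportional to $\ell$ satisfies the Seshadri bound of Theorem~\ref{F}. Then the mean of $\hd$ over $S^\circ$, for the pulled back hyperbolic area, is at most $C$.
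\end{proposition}
\begin{proof}
Let $r\ell$ be the normalised class, and put $L_0=rL-a\fb$ with $a$ chosen so that $L_0^{2n+1}=0$. The relative ample model of $L$ is flat and projective over $S$. Its fibres are crepant birational contractions of those of $\cX$, so the contraction is an isomorphism outside a subset of codimension at least three in the model. The bundle $\pi_*K_{\cX/S}$ is the $n$-th power of the tautological bundle pulled back from $\Gamma_\ell\backslash\Hy_\ell$. So $\delta$ is a positive dimensional constant times $\operatorname{Area}(S)$. Apply Theorem~\ref{E} to a rational class $tL_0$ with $1\leq t\leq2$, using \eqref{eq:vol}. We obtain
\begin{equation}\label{eq:alg}
c_2(\cX/S)\cdot L_0^{2n-1}\leq C\operatorname{Area}(S).
\end{equation}

It remains to compare this number with $\int\hd\,dA$. Choose a smooth closed $(1,1)$-form $\theta$ in the class $L_0$ which is semipositive on fibres. Adding a form from $S$, we arrange that $\pi_*\theta^{2n+1}=0$. Over $S^\circ$, let $u$ be the fibrewise Ricci-flat potential with $\sum_{j=0}^{2n}\int u\,(\theta+dd^cu)^j\theta^{2n-j}=0$ on each fibre. Then $\pi_*(\theta+dd^cu)^{2n+1}=0$, so $\theta+dd^cu=\rho$ by Lemma~\ref{lem:h}(1).

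Let $g'$ be a smooth Hermitian metric on $T_{\cX/S}$. Over $S^\circ$ write $c_2(g)-c_2(g')=dd^c\gamma$, where $\gamma$ is the Bott--Chern form. Then
$$\pi_*(c_2(g)\rho^{2n-1})=\pi_*(c_2(g')\theta^{2n-1})+dd^cf,\qquad f=\pi_*(\gamma\rho^{2n-1})+\sum_{j=0}^{2n-2}\pi_*\big(u\,c_2(g')\rho^j\theta^{2n-2-j}\big).$$

We claim that $f$ is bounded above. Its first term is a positive multiple of Donaldson's functional of $g$ relative to $g'$. This is non-positive, because Hermite--Einstein metrics minimise that functional \cite{Don87}. Next, $u$ is bounded, by the uniform estimate for Monge--Amp\`ere equations in big semipositive classes \cite[Theorem~A]{DGG23}. That estimate depends only on a Skoda integrability constant and on an $L^p$ bound for the density, both of which are uniform in a smooth proper family. Near each point of $S$, the form $c_2(g')$ is dominated on the fibres by a multiple of the square of a smoothly varying K\"ahler form. So the remaining terms of $f$ are bounded by intersection numbers. This proves the claim.

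By Lemma~\ref{lem:h}(2) and Lemma~\ref{lem:below}, $dd^cf$ is bounded below by a smooth form on $S$. So $f$ extends to a quasi-subharmonic function on $S$, and $dd^cf$ has non-negative mass at the punctures. Hence $\int_{S^\circ}dd^cf\leq0$, and
$$a_n\vol(X)\int_{S^\circ}\hd\,dA\leq c_2(\cX/S)\cdot L_0^{2n-1}.$$
Now combine this with \eqref{eq:alg} and \eqref{eq:vol}.
\end{proof}

\subsection{Proof of the main theorems}\label{sec:end}

\begin{proof}[Proof of Theorem~\ref{B}]
\textbf{Step I: the mean of $\hd$.} Choose a rational point $x\in U$. By Theorem~\ref{F}, infinitely many primitive classes $\ell_i\in x^\perp$ satisfy the hypothesis of Proposition~\ref{prop:curve}. Since $x^\perp$ is positive definite, $q(\ell_i)\to\infty$. The corresponding closed orbits of $\SO^\circ(2,1)$ in $\Gamma\backslash\SO^\circ(3,1)$ may therefore be taken to be distinct. The subgroup $\SO^\circ(2,1)$ is maximal among proper connected subgroups, so by the theorem of Mozes and Shah \cite{MS95} their invariant probability measures converge to Haar measure.

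Project to the unit tangent bundle of $\Gamma\backslash\Hy$. The function $\hd$ is continuous and bounded below on an open set which has full mass for all these measures. Its integral is therefore lower semicontinuous along the sequence. So $\hd$ is integrable, with mean at most $C$. Let $\bar\hd$ be its average over the unit spheres. Theorem~\ref{D} gives $\Delta_{\Hy}\En+\En\leq\bar\hd$ on $\Gamma\backslash U$.

\textbf{Step II: the mean of $\En$.} The complement of $\Gamma\backslash U$ is compact and countable. Cover it by finitely many balls of radii $r_i$ with $\sum r_i^{1/2}$ arbitrarily small. Let $\eta$ be the product of standard cutoff functions vanishing on these balls. In dimension three,
$$\int|\Delta_{\Hy}\eta|\leq C\sum r_i+C\Big(\sum r_i^{1/2}\Big)^2,$$
which tends to zero, while $\eta\to1$ in measure.

The function $\chi(t)=k(1-e^{-t/k})$ is bounded, increasing and concave on $[0,\infty)$. So $\Delta_{\Hy}\chi(\En)\leq\chi'(\En)(\bar\hd-\En)$. Multiply by $\eta$, integrate, and pass to the limit. This gives
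$$\int e^{-\En/k}\,\En\leq\int e^{-\En/k}\,\bar\hd.$$
Letting $k\to\infty$, the mean of $\En$ is at most the mean of $\hd$. So some normalised metric has $\En\leq C$. Theorem~\ref{C} bounds its curvature and diameter, and \eqref{eq:vol} bounds its volume below.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
Suppose first that $q$ represents zero, which is automatic for $b_2\geq5$. Here we repeat the argument of \cite[Corollary~1.3]{EM26}. Deform $X$ so that its Picard group is generated by an isotropic class, which is then nef up to sign. A non-trivial nef isotropic line bundle defines a Lagrangian fibration \cite[Theorem~1.2]{EM26}. Lagrangian fibred IHS manifolds of dimension $2n$ lie in finitely many deformation classes \cite[Theorem~B and Appendix~A]{EFGMS}.

Otherwise $b_2=4$ and $q$ is anisotropic. By Theorem~\ref{B} and Cheeger's finiteness theorem \cite{Che70}, there are finitely many possible diffeomorphism types. A fixed compact manifold carries finitely many deformation classes of IHS structures \cite{Huy03}.
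\end{proof}

\section{Examples}

\subsection{Anisotropic forms}
For a prime $p\equiv7\pmod8$, the form $x_1^2+x_2^2+x_3^2-px_4^2$ is anisotropic over $\Q$. These forms are pairwise non-similar, and none of them allows a Lagrangian fibration. By Theorem~\ref{A}, only finitely many of them can be rationally similar to the Beauville--Bogomolov--Fujiki form of an IHS manifold of a given dimension.

\subsection{Families of K3 surfaces}
Let $\cX\to S$ be a non-isotrivial complete family of polarised K3 surfaces with at most ADE singularities, of degree $2e$. Suppose some smooth fibre has Picard rank one. An irreducible curve $\Gamma$ on that fibre with a point of multiplicity $m$ satisfies $m(m-1)\leq\Gamma^2+2$. So the Seshadri constants of the polarisation are at least $\sqrt{2e}/3$. Add a rational multiple of a fibre to the polarisation $L$ so that $L^3=0$. Theorem~\ref{E}, applied to $L/\lceil\sqrt{2e}\rceil$, gives
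$$c_2(\cX/S)\cdot L\leq C\sqrt e\,\deg\pi_*K_{\cX/S}$$
with an absolute constant $C$.

\end{document}
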